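\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\N}{\mathfrak{N}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\tU}{\widetilde{U}}
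\newcommand{\ii}{\mathbf{i}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\eu}{eu}

\title{Geometric realization of generalized quantum affine\\ Schur-Weyl duality in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To every family of real simple modules over a quantum affine algebra, Kang-Kashiwara-Kim's construction attaches a bimodule over this algebra and a quiver Hecke algebra. Fujita realized the bimodule geometrically when the algebra is of untwisted type $\mathsf{ADE}$ and the modules are fundamental. We remove both restrictions. For every affine type, twisted or not, and every family of real simple modules, we identify the bimodule with an equivariant vanishing cycle cohomology of the fiber product of a relative quiver Grassmannian and Lusztig's quiver flag variety. The modules are not assumed to be cluster monomials.
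\end{abstract}

\section{Introduction}

The quantum affine Schur-Weyl duality \cite{CP96} rests on two commuting actions on a tensor power of the affinized vector representation, one of $U_q(L\mathfrak{sl}_{n+1})$ and one of an affine Hecke algebra. Ginzburg-Reshetikhin-Vasserot \cite{GRV94} explained both by geometry. The tensor power is the equivariant $K$-group of a fiber product of two varieties over the nilpotent cone, and each algebra acts by convolution along one factor.

Kang-Kashiwara-Kim \cite{KKK18} extended the algebraic side much further (see also \cite{KKOP}). Let $U$ be a quantum loop algebra of any type, possibly twisted. Let $\{L_j\}_{j\in J}$ be a family of finite-dimensional simple $U$-modules which are \emph{real}, i.e.~each $L_j\otimes L_j$ is simple. The pole orders of the normalized $R$-matrices define a quiver $\Gamma$ on the set $J$. For each dimension vector $\beta$, the completed quiver Hecke algebra $\hH_\Gamma(\beta)$ acts by $U$-linear maps on a direct sum $\hV^{\otimes\beta}$ of tensor products of the affinized modules $L_j$.

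Fujita \cite{Fuj20} found the geometric counterpart for the family attached to a Dynkin quiver. He identified $\hV^{\otimes\beta}$ with the completed equivariant $K$-group of the fiber product of a graded Nakajima variety and a quiver flag variety. In \cite{Fuj22} he extended this to all families of fundamental modules in untwisted type $\mathsf{ADE}$, which is the most general result known to us. He also noted there that the method does not reach the other types. Both restrictions come from Nakajima's varieties, which are attached to simply-laced diagrams and produce tensor products of fundamental modules.

In this paper we treat the whole range of Kang-Kashiwara-Kim's construction. Let $E_\beta$ be the space of representations of $\Gamma$ of dimension $\beta$, with its symmetry group $G_\beta$, and let $\F_\beta\to E_\beta$ be the quiver flag variety. In place of Nakajima's varieties we use the Jacobian algebra $\Lambda$ of Hernandez-Leclerc \cite{HL16}. We attach to each $L_j$ a rigid map between two injective $\Lambda$-modules, and show that $E_\beta$ is a transversal slice at a direct sum of these maps. Thus $E_\beta$ parametrizes a family of $\Lambda$-modules, namely the kernels. Let $\pi:\M_\beta\to E_\beta$ be the relative Grassmannian of their submodules. It carries the vanishing cycle complex $\varphi$ of the potential of $\Lambda$.

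\begin{Thm}[= Theorem \ref{Thm:main}]\label{Thm:intro}
For every $U$, every family of real simple $U$-modules and every $\beta$, there is an isomorphism of $(U,\hH_\Gamma(\beta))$-bimodules
$$
\hV^{\otimes\beta}\;\cong\;H^*_{G_\beta}\bigl(\M_\beta\times_{E_\beta}\F_\beta,\ \mathrm{pr}_1^!\varphi\bigr)^\wedge .
$$
On the right hand side, the Drinfeld generators of $U$ act by Hecke correspondences, and $H_\Gamma(\beta)\cong H_*^{G_\beta}(\F_\beta\times_{E_\beta}\F_\beta)$ acts by convolution.
\end{Thm}

We work with completed cohomology instead of completed $K$-theory. In the setting of \cite{Fuj20} the two are identified by the Riemann-Roch map. When $\Gamma$ is a Dynkin quiver, the sheaf-theoretic part of \cite{Fuj20} extends as well.

\begin{Cor}[= Corollary \ref{Cor:Dynkin}]
If $\Gamma$ is of type $\mathsf{ADE}$, then $\pi_*\varphi$ is a semisimple complex, and its completed Yoneda algebra is the centralizer of $\hH_\Gamma(\beta)$ in $\hV^{\otimes\beta}$. The multiplicity spaces of $\pi_*\varphi$ are the images of the simple modules under the duality functor.
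\end{Cor}

The proof of Theorem \ref{Thm:intro} compares two lattices in one simple module over a field of fractions, as in Nakajima's treatment of tensor products \cite{Nak01t}. We obtain one inclusion from a push-forward which commutes with the raising operators, and the other from a pull-back which commutes with the lowering operators. We also need to know that a real simple module comes from a rigid map, that it is the cohomology of the Grassmannian of the kernel, and that pole orders are dimensions of normal spaces. We prove these statements in Section \ref{Sec:tensor}.

Several ingredients have precedents. Varagnolo-Vasserot \cite{VV23a,VV23b} made untwisted quantum loop algebras act on critical $K$-theory and cohomology, realized the Kirillov-Reshetikhin modules there, and expected the same for all cluster monomials. Simple modules are studied through critical $K$-theory by Negu\c{t} \cite{Neg25} and Naoi \cite{Nao26}, and Proposition \ref{Prop:Euler} should be compared with \cite{Neg25}. For $R$-matrices in critical cohomology see \cite{COZZ}. Generic kernels were proposed as a model for real simple modules in \cite{HL16}. Formulas for pole orders of the kind given in Proposition \ref{Prop:pole} were conjectured for Kirillov-Reshetikhin modules in \cite{FM} and proved in special cases in \cite{Fuj22,Fuj24}. Cluster monomials are treated in \cite{CFM}. The passage from Nakajima's varieties to families of quiver Grassmannians over the dual space goes back to \cite{Nak11}.

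Section \ref{Sec:setup} introduces the algebras and varieties. Section \ref{Sec:conv} contains two lemmas on vanishing cycles and the construction of the Hecke operators. Section \ref{Sec:tensor} deals with tensor products and real simple modules, and Section \ref{Sec:SW} with the bimodule.

\paragraph{Convention.}
Varieties and quiver representations are over $\C$. Sheaves, cohomology and $U$-modules are over an algebraic closure $\kk$ of $\C(q)$, and $U$-modules are of type $1$. Functors on sheaves are derived, and $H_*$ is Borel-Moore homology. For a graded space, $(-)^\wedge$ is the product of its homogeneous components. We omit degree shifts when they play no role. Linear maps between spaces graded by the vertices of a quiver preserve this grading.

\section{Quantum loop algebras and quiver Grassmannians}\label{Sec:setup}

\subsection{Notation}

Let $\g$ be a simple Lie algebra with Cartan matrix $(c_{ij})_{i,j\in I}$. Let $\sd_i$ be the coprime positive integers for which $b_{ij}=\sd_ic_{ij}$ is symmetric, and put $q_i=q^{\sd_i}$ and $\sd=\max\sd_i$. Let $\sigma$ be a diagram automorphism, possibly trivial, and let $\omega$ be a root of unity of the same order. We denote by $\hI$ the quotient of $I\times\kk^\times$ by $(i,a)\sim(\sigma i,\omega a)$, and by $[i,a]$ the class of $(i,a)$.

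Let $U$ be the quantum loop algebra of $(\g,\sigma)$. It is generated by the coefficients of the Drinfeld currents $x_i^\pm(z)=\sum_r x^\pm_{i,r}z^{-r}$ and $\psi_i^\pm(z)=\sum_{\pm r\ge0}\psi^\pm_{i,r}z^{-r}$ \cite{Bec94,Dam12}. Put
$$\zeta_{ij}(z)=\frac{z-q^{b_{ij}}}{q^{b_{ij}}z-1}.$$
After rescaling the $x_i^+(z)$, the following relations hold, where $s$ runs over the integers modulo the order of $\sigma$.
\begin{itemize}
\item[(R0)] The $\psi^\pm_{i,r}$ commute, $\psi^+_{i,0}\psi^-_{i,0}=1$, $x^\pm_{\sigma i,r}=\omega^rx^\pm_{i,r}$ and $\psi^\pm_{\sigma i,r}=\omega^r\psi^\pm_{i,r}$.
\item[(R1)] $\psi_i^\epsilon(z)x_j^\mp(u)=\prod_s\zeta_{i,\sigma^sj}(z/\omega^su)^{\pm1}\,x_j^\mp(u)\psi_i^\epsilon(z)$ for $\epsilon\in\{+,-\}$.
\item[(R2)] $[x^+_{i,r},x^-_{j,r'}]=\sum_{s:\,\sigma^si=j}\omega^{sr'}(\psi^+_{i,r+r'}-\psi^-_{i,r+r'})$.
\end{itemize}
Let $\tU$ be the algebra defined by (R0)--(R2) alone. The usual Verma module argument shows that a simple highest weight $\tU$-module is determined by its highest $\ell$-weight, i.e.~by the eigenvalues of the $\psi^\pm_{i,r}$ on its top vector. This holds over any extension field of $\kk$, and it will spare us the other relations of $U$.

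For $k\in\hI$, define $\ell$-weights $Y_k$ and $A_k$ by
$$
Y_k(z)_i=\prod_{a:\,[i,a]=k}q_i\frac{z-aq_i^{-1}}{z-aq_i},\qquad
A_k^{-1}(z)_i=\prod_{(j,a)\in k}\zeta_{ij}(z/a).
$$
Then $A_{[j,a]}$ is the product of $Y_{[j,aq_j]}$ and a Laurent monomial in the $Y_{[i,aq^s]}$ with $s<\sd_j$. For a finitely supported $v\in\Z_{\ge0}^{\hI}$, we put $A^{-v}=\prod A_k^{-v_k}$ and $|v|=\sum v_k$. The $\ell$-weight $A^{-v}$ determines $v$.

\subsection{Simple modules and $R$-matrices}

We use the coproduct $\Delta e_i=e_i\otimes K_i^{-1}+1\otimes e_i$, $\Delta f_i=f_i\otimes1+K_i\otimes f_i$. For $i\in I$, the Chevalley generators $e_i,f_i$ are multiples of $x_{i,0}^+,x^-_{i,0}$. Let $h_{i,r}$ $(r\ne0)$ be the coefficients of $\log(\psi_i^\pm(z)/\psi^\pm_{i,0})$. By (R1), $x^\pm_{i,r}$ is a multiple of $[h_{i,r},x^\pm_{i,0}]$.

Let $\cO=\kk[\![x_1,\dots,x_d]\!]$, with fraction field $\bK$. For finite-dimensional simple modules $L_1,\dots,L_d$, put
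$$\hV(L_1,\dots,L_d)=L_1\otimes\dots\otimes L_d\otimes\cO,$$
where the action of a generator of loop degree $r$ on the $\nu$-th factor is multiplied by $e^{rx_\nu}$. We need the following known facts.
\begin{itemize}
\item[(U1)] Each Laurent monomial $m$ in the $Y_k$ is the highest $\ell$-weight of a simple $U$-module $L(m)$. It is finite-dimensional if and only if $m$ is dominant, i.e.~has no negative exponent. All finite-dimensional simple modules arise in this way \cite{CP94,CP98,Her10}.
\item[(U2)] $\Delta h_{i,r}-h_{i,r}\otimes1-1\otimes h_{i,r}\in\sum_{\gamma>0}U_{-\gamma}\otimes U_\gamma$, where the subscripts are classical weights \cite[\S7]{Dam98}, \cite[\S7]{Dam00}. In particular, $\ell$-weights multiply in tensor products.
\item[(U3)] $\hV(L_1,\dots,L_d)_\bK$ is a simple $U\otimes\bK$-module (a standard consequence of \cite[\S9]{Kas02}).
\item[(U4)] All tensor powers of a real simple module are simple \cite{KKKO}.
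\end{itemize}
We write $L(m)_v$ for the generalized $\ell$-weight space of $L(m)$ of $\ell$-weight $mA^{-v}$.

By (U3), there is a unique $U$-linear map
$$R_\nu:\hV(\dots,L_\nu,L_{\nu+1},\dots)_\bK\to\hV(\dots,L_{\nu+1},L_\nu,\dots)_\bK$$
which preserves the top vectors and is semilinear for the exchange $s_\nu$ of $x_\nu$ and $x_{\nu+1}$. This is the normalized $R$-matrix. Its pole order $\oo(L_1,L_2)$ is the least $n\ge0$ such that $(x_1-x_2)^nR_1$ maps $\hV(L_1,L_2)$ into $\hV(L_2,L_1)$.
\begin{itemize}
\item[(U5)] A finite list of fundamental modules $L(Y_k)$ can be ordered so that $\oo(L_\nu,L_{\nu'})=0$ for $\nu<\nu'$. Then the top vector generates $L_1\otimes\dots\otimes L_d$, and every non-zero submodule of $L_d\otimes\dots\otimes L_1$ contains the top vector \cite[\S9]{Kas02}.
\end{itemize}

\subsection{Hernandez-Leclerc's algebra}

Let $\widehat Q$ be the quiver with vertex set $\hI$ and an arrow $[i,a]\to[j,aq^{b_{ij}}]$ whenever $b_{ij}\ne0$. We call this arrow $\ve_i$ if $i=j$ and $\alpha_{ji}$ otherwise, and say that it has degree $b_{ij}$. Each connected component of $\widehat Q$ is a copy of a component for $\sigma=1$, and there are no loops. Let $\Lambda$ be the Jacobian algebra of the potential
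$$\sum\ve_i^{-c_{ij}}\alpha_{ij}\alpha_{ji},$$
where the sum is over all starting vertices $[i,a]$ and all $j$ with $c_{ij}<0$ \cite{HL16}.

Forgetting the spectral parameters in a component and rescaling the arrows gives a generalized preprojective algebra of finite type. That algebra is a finitely generated module over the polynomial ring in its central element $\sum_i\ve_i^{\sd/\sd_i}$ \cite{GLS,FM}. Hence the paths between two given vertices span a finite-dimensional subspace of $\Lambda$. Moreover, the potential is homogeneous for the positive weights $2\sd_i$ on $\ve_i$ and $b_{ij}+4$ on $\alpha_{ij}$. So all finite-dimensional $\Lambda$-modules are nilpotent.

For a finite-dimensional $\hI$-graded space $W$, let $\I(W)$ be the injective $\Lambda$-module with $\Hom_\Lambda(V,\I(W))=\Hom(V,W)$. It is the union of its finite-dimensional submodules. We put
$$
W^+_{[i,aq_i]}=W_{[i,a]}=W^-_{[i,aq_i^{-1}]},\qquad \I^\pm=\I(W^\pm),\qquad m_W=\prod_kY_k^{\dim W_k},
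$$
$$
g^\pm(v)=\sum_kv_k\dim W^\pm_k,\qquad g=g_W=g^+-g^-.
$$
For $\xi\in\Hom_\Lambda(\I^+,\I^-)$ put $K_\xi=\Ker\xi$, and define $E(V,\xi)$ by the exact sequence
\begin{equation}\label{Eq:E}
0\to\Hom_\Lambda(V,K_\xi)\to\Hom_\Lambda(V,\I^+)\to\Hom_\Lambda(V,\I^-)\to E(V,\xi)\to0 .
\end{equation}
The functor $E(-,\xi)$ turns injections into surjections. For a second map $\xi':\I'^+\to\I'^-$ we put $E(\xi',\xi)=E(K_{\xi'},\xi)$, as in \cite{DF}. This is the quotient of $\Hom_\Lambda(\I'^+,\I^-)$ by the span of the maps factoring through $\xi$ or $\xi'$. We call $\xi$ \emph{rigid} if $E(\xi,\xi)=0$. Equivalently, its orbit under $\Aut\I^+\times\Aut\I^-$ is open.

\begin{Lem}\label{Lem:fund}
(1) If $W$ is one-dimensional, at the vertex $[i,a]$, then the map $\I^+\to\I^-$ given by $\ve_i$ is rigid.

(2) The kernel of every rigid map is finite-dimensional.
\end{Lem}
\begin{proof}
(1) The space $\Hom_\Lambda(\I^+,\I^-)$ is spanned by the paths from $[i,aq_i^{-1}]$ to $[i,aq_i]$, which have degree $2\sd_i>0$. It suffices to rewrite such a path, up to sign, so that it ends with $\ve_i$. Cut it at the arrows joining a long node and a short node (all nodes are long if $\sd=1$). The relations $\ve_j^{-c_{jl}}\alpha_{jl}=-\alpha_{jl}\ve_l^{-c_{lj}}$ allow us to move any $\ve$ inside its piece, and to move a product of $\ve$'s of degree $2\sd$ anywhere. If the rewriting is impossible, then the last piece and the long pieces contain no $\ve$, and each remaining piece has degree less than $2\sd$. There are two cutting arrows, of degree $-\sd$, for each remaining piece. So the total degree is at most $0$, a contradiction.

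(2) The kernel in (1) is dual to the space of paths ending at $[i,aq_i]$ modulo those ending with $\ve_i$. This is finite-dimensional by the finite generation recalled above. Taking direct sums, we get for any $W$ a map whose kernel has some finite dimension $n$. The maps whose kernel contains a submodule of dimension $n+1$ form a closed invariant subset, since the Grassmannian of such submodules of $\I^+$ is projective (see below). This subset is proper, so it misses the open orbit.
\end{proof}

\subsection{Graded quiver varieties}\label{Ssec:var}

Let $R_v$ be the space of representations $B$ of $\widehat Q$ on a graded space $V$ of dimension $v$, and let $G_v=\prod GL(V_k)$. The trace $w$ of the potential is a function on $R_v$. Its critical locus consists of the $\Lambda$-modules and lies in $w^{-1}(0)$. A pair $(B,b)$ with $b\in\Hom(V,W^+)$ is \emph{stable} if $\Ker b$ contains no non-zero subrepresentation. The moduli space $X_v$ of stable pairs is smooth, and projective over $R_v/\!/G_v$ \cite{ER}. The critical locus of $w$ on $X_v$ is the quiver Grassmannian $\Gr_v(\I^+)$. It lies over the origin, so it is projective.

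Fix an integer $N$, and put
$$\bM(W,W')=\bigoplus_{p:\,k\to l}\Hom(W^+_l,W'^-_k),\qquad\bM=\bM(W,W),$$
where $p$ runs over the paths of length at most $N$. For $\eta\in\bM(W,W')$, put $\eta(B,b)=\sum_p\eta_p\,b_l\,B_p\in\Hom(V,W'^-)$. On $\Lambda$-modules, $b\mapsto\eta(B,b)$ is composition with a homomorphism $\I^+\to\I'^-$, which we also call $\eta$. In each argument we take $N$ so large that all homomorphisms arise in this way, and that $N$ exceeds the dimensions of the finitely many kernels and dimension vectors under discussion.

For $|v|\le N$ and $(B,b)$ stable, the map $\bM\to\Hom(V,W^-)$, $\eta\mapsto\eta(B,b)$, is surjective. Therefore
$$\N_v=\{(B,b,\eta)\in X_v\times\bM\mid\eta(B,b)=0\}$$
is a vector bundle over $X_v$. The variety $\N=\bigsqcup_{|v|\le N}\N_v$ has finitely many components. The critical locus of $w$ on $\N$ consists of the pairs $(\eta,V)$ where $V\subset K_\eta$ is a submodule of dimension at most $N$. It is projective over $\bM$.

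\section{Convolution and vanishing cycles}\label{Sec:conv}

\subsection{Preliminaries on vanishing cycles}

For a regular function $w$, we normalize the vanishing cycle functor as $\phi_w\mathcal G=(R\Gamma_{\operatorname{Re}w\le0}\,\mathcal G)|_{w=0}$. It preserves perversity and commutes with proper push-forward, smooth pull-back and Verdier duality. For a smooth quasi-projective variety $Y$ with a function $w$, put $H(Y,w)=H^*(Y,\phi_w\kk)$. These groups have pull-backs along all morphisms compatible with the functions, and push-forwards along proper ones. The compactly supported version $H_c(Y,w)$ is dual to $H(Y,w)$.

We also use the Thom-Sebastiani isomorphism \cite{Mas01} and the following fact. If $\C^\times$ acts on $Y$ preserving $w$, then hyperbolic localization to the fixed locus commutes with $\phi_w$ \cite{Ric19}, \cite[\S5]{Nak17}. Thus it sends $\phi_w\kk$ to the vanishing cycle complex of the fixed locus, up to a shift on each connected component.

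Call a class in $H(Y,w)$ \emph{extendable} if it comes from $H(\overline Y,w)$, where $\overline Y$ is smooth and quasi-projective, contains $Y$ as a dense open subset, and $w$ extends to a proper function on $\overline Y$. Such a $\overline Y$ exists by resolution of singularities. The next lemma copies the familiar behavior of the lowest weight part of the cohomology of a smooth variety.

\begin{Lem}\label{Lem:ext}
(1) Extendability does not depend on $\overline Y$, and is preserved by pull-backs.

(2) An extendable class on an open subset of $Y$ is the restriction of an extendable class on $Y$.

(3) If the critical locus of $w$ is compact, then every class is extendable.
\end{Lem}
\begin{proof}
Let $f:Y'\to Y$ be compatible with the functions. Resolving the closure of its graph in $\overline Y{}'\times_\C\overline Y$, we get a smooth $\widetilde Y$ with maps $\tilde f:\widetilde Y\to\overline Y$ and $p:\widetilde Y\to\overline Y{}'$, where $p$ is proper and is an isomorphism over $Y'$. If $\bar\alpha$ extends $\alpha$, then $p_*\tilde f^*\bar\alpha$ extends $f^*\alpha$. This proves (1), the independence being the case $f=\mathrm{id}$. For (2), use the components of $\overline Y$ which meet the open subset. In (3), the support of $\phi_w\kk$ on $Y$ is open and closed in its support on $\overline Y$.
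\end{proof}

The computation in the following proof is that of Behrend-Bryan-Szendr\H{o}i \cite{BBS}.

\begin{Lem}\label{Lem:nonzero}
Let $\Pi:Y\to S$ be a projective $\C^\times$-equivariant morphism, where $Y$ is smooth and connected, and $S$ is affine and contracted to a point by the action. Let $w$ be a function on $S$ of weight one. If $w$ has a critical point on $Y$, then $H(Y,w)\neq0$.
\end{Lem}
\begin{proof}
The complex $R\Gamma_{\operatorname{Re}w\le0}\Pi_*\kk$ is $\mathbb R_{>0}$-equivariant. So its cohomology over $S$ and over $w^{-1}(0)$ both equal its stalk at the fixed point. Hence $H(Y,w)=H^*(Y,F)$ with $F=w^{-1}(1)\subset Y$. If this vanishes, then Poincar\'e duality for $Y$ and $F$ shows that the class $[Y]-[\mathbb A^1][F]$ has zero Hodge-Deligne polynomial.

Now decompose $Y$ into the Bia\l ynicki-Birula affine bundles over the fixed components $C$, of ranks $n_C$. On the fiber over $y\in C$, the function $w$ is linear in homogeneous coordinates, since it has weight one. It is zero exactly when $y$ is critical. Therefore
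$$[Y]-[\mathbb A^1][F]=\sum_C[\mathbb A^{n_C}][C\cap\operatorname{Crit}w].$$
The critical locus is closed and invariant, so it contains a fixed point. The sum is thus the class of a non-empty variety, whose Hodge-Deligne polynomial is non-zero.
\end{proof}

We denote by $\varphi$ the complex $\phi_w\kk$ on the stack $[R_v/G_v]$, and also its pull-back to any variety carrying a family of $\Lambda$-modules. The varieties $X_v$ and $\N_v$ are smooth over this stack, so $\varphi$ is their own vanishing cycle complex. Let $\A=\bigoplus_v\A_v$ be the push-forward of $\varphi$ along $\N\to\bM$. Each $\A_v$ is self-dual up to a shift, its stalk at $\eta$ is $H^*(\Gr_v(K_\eta),\varphi)$, and $\A_0=\kk_\bM$.

\subsection{Hecke correspondences}

Let $G\subset\prod GL(W_k)$ be a connected reductive subgroup. Choose $v_0$ larger than all $v$ occurring in $\N$. Then $\N$ is projective over $S=(R_{v_0}/\!/G_{v_0})\times\bM$, and $w$ descends to $S$. By \cite[Theorem 8.6.7]{CG97}, the convolution algebra $H_*^G(\N\times_S\N)$ is the Yoneda algebra of the push-forward of $\kk_\N$ to $S$. Applying $\phi_w$ and pushing forward to $\bM$, we get a homomorphism
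$$H_*^G(\N\times_S\N)^\wedge\to\Ext_G^*(\A,\A)^\wedge .$$
We now define elements of the left hand side, in the manner of \cite{Nak01,VV23b}.

Let $\fP_{v,k}$ parametrize the points of $\N_{v+k}$, with underlying representation $V'$, together with a subrepresentation $V\subset V'$ of dimension $v$. Let $p,p'$ be its projections to $\N_v,\N_{v+k}$, and put $t=c_1(V'/V)$. Put
$$V_k^{\rm out}=W^+_k\oplus\bigoplus_{k\to l}V_l,\qquad V_k^{\rm in}=\bigoplus_{l\to k}V_l .$$
By stability, giving $V'$ amounts to giving a line in $V_k^{\rm out}/V_k$. So $\fP_{v,k}$ is a vector bundle over a projective bundle over $X_v$. It is smooth, and
\begin{equation}\label{Eq:dim}
\begin{aligned}
\dim\N_v&=\dim\bM+g(v)+\textstyle\sum_{k\to l}v_kv_l-\sum_kv_k^2,\\
\dim\fP_{v,k}&=\dim\N_v+\dim V_k^{\rm out}-v_k-1-\dim W_k^-\\
&=\dim\N_{v+k}+v_k-\dim V^{\rm in}_k .
\end{aligned}
\end{equation}
Thus $\fP_{v,k}$ is the transversal zero locus of a section of $\Hom(V'/V,W^-_k)$ in a projective bundle over $\N_v$. It is also the transversal zero locus of a section of $\Hom(V_k^{\rm in},V'/V)$ in the bundle of hyperplanes of $V'_k$ over $\N_{v+k}$.

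We write $y\in V_k$ when $y$ runs over the Chern roots of $V_k$, and $\eu(V_k-t)=\prod_{y\in V_k}(y-t)$. Let $\Res_t$ be the coefficient of $t^{-1}$, denominators being expanded for large $t$. Then
\begin{equation}\label{Eq:push}
\begin{aligned}
p_*f(t)&=-\Res_t f(t)\frac{\eu(W_k^--t)\eu(V_k-t)}{\eu(V_k^{\rm out}-t)},\\
p'_*f(t)&=\Res_tf(t)\frac{\eu(t-V_k^{\rm in})}{\eu(t-V'_k)}.
\end{aligned}
\end{equation}

Let $\psi_i^+(z)$ and $\psi_i^-(z)$ be the expansions at $z=\infty$ and $z=0$ of the diagonal class
$$\psi_i(z)=\prod_l\prod_{y\in W_l}Y_l(ze^{-y})_i\cdot\prod_l\prod_{y\in V_l}A_l^{-1}(ze^{-y})_i .$$
Let $k=[i,a]$. At $z=ae^t$, the first factor equals $\theta_k(t)\eu(W_k^--t)/\eu(W_k^+-t)$ for a unit $\theta_k(t)\in H_G^*(\mathrm{pt})^\wedge[\![t]\!]$. If $n_{kl}$ is the number of arrows $k\to l$, then
$$A_l^{-1}(ae^t)_i=(-1)^{\delta_{kl}}\,t^{n_{lk}}(-t)^{-n_{kl}}\,\kappa_{kl}(t),\qquad\kappa_{kl}\in\kk[\![t]\!]^\times .$$
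The identities $\zeta_{ij}(z)\zeta_{ji}(z^{-1})=1$, $\zeta_{ii}(1)=-1$ and $\zeta_{ij}(-1)=1$ give $\kappa_{kl}(t)\kappa_{lk}(-t)=1$ and $\kappa_{kk}(0)=1$. Order $\hI$ totally, and let $\gamma_{kl}$ be $\kappa_{kl}$, $\kappa_{kk}^{1/2}$ or $1$ according as $k<l$, $k=l$ or $k>l$. Then $\gamma_{kl}(t)/\gamma_{lk}(-t)=\kappa_{kl}(t)$ and $\gamma_{kk}(0)=1$. With $k=[i,a]$ in each summand, we define
\begin{align*}
x^+_{i,r}&=-\sum_{a\in\kk^\times}\sum_v(ae^t)^r\,\theta_k(t)\prod_l\prod_{y\in V_l}\gamma_{kl}(t-y)\cdot[\fP_{v,k}],\\
x^-_{i,r}&=\sum_{a\in\kk^\times}\sum_v(ae^t)^r\prod_l\prod_{y\in V_l}\gamma_{lk}(y-t)^{-1}\cdot[\fP_{v,k}].
\end{align*}
Here $x^+_{i,r}$ goes from $\N_{v+k}$ to $\N_v$, and $x^-_{i,r}$ goes the other way. The sums are finite.

\begin{Prop}\label{Prop:rel}
These classes satisfy (R0)--(R2) on the components with $|v|<N$.
\end{Prop}
\begin{proof}
(R0) is clear. (R1) holds because $p'^*\psi_i(z)=A_k^{-1}(ze^{-t})_i\,p^*\psi_i(z)$ on $\fP_{v,k}$.

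For (R2), let $\mathsf e$ and $\mathsf f$ be the summands of $x^+_{i,r}$ and $x^-_{j,r'}$ indexed by $a$ and $a'$. Put $k=[i,a]$, $l=[j,a']$, and call the two Chern classes $t$ and $t'$. The product $\mathsf{fe}$ is computed on the space of triples $V^1\supset V^0\subset V^2$, and $\mathsf{ef}$ on the space of triples $V^1\subset V^3\supset V^2$. Where $V^1$ and $V^2$ are distinct points of $\N$, the formulas $V^3=V^1\oplus_{V^0}V^2$ and $V^0=V^1\cap V^2$ identify the two spaces. There they form a vector bundle over an open subset of a fiber product of two projective bundles. By \eqref{Eq:dim}, this smooth variety has the expected dimension in both descriptions, so both intersections are transversal. The class defining $\mathsf{ef}$ has the extra factors $\gamma_{kl}(t-t')$ and $\gamma_{kl}(t-t')^{-1}$, which cancel.

It follows that $[\mathsf e,\mathsf f]=0$ if $k\ne l$. If $k=l$, the commutator is pushed forward from the diagonal, so it is determined by its value on $1\in H^*_G(\N_v)$. Put
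\begin{align*}
F^+(t)&=(ae^t)^r\theta_k(t)\frac{\eu(W_k^--t)\eu(V_k-t)}{\eu(V_k^{\rm out}-t)}\prod_{l'}\prod_{y\in V_{l'}}\gamma_{kl'}(t-y),\\
F^-(t)&=(a'e^t)^{r'}\frac{\eu(t-V_k^{\rm in})}{\eu(t-V_k)}\prod_{l'}\prod_{y\in V_{l'}}\gamma_{l'k}(y-t)^{-1}.
\end{align*}
By \eqref{Eq:push}, both $\mathsf{ef}(1)$ and $\mathsf{fe}(1)$ are given by
$$\Res_t\Res_{t'}\frac{F^+(t)F^-(t')}{\gamma_{kk}(t-t')\,(t'-t)},$$
with $|t'|>|t|$ in the first case and $|t|>|t'|$ in the second. Their difference is
$$\Res_tF^+(t)F^-(t)=(a'/a)^{r'}\Res_t\,(ae^t)^{r+r'}\psi_i(ae^t).$$
The condition $k=l$ means $(j,a')=(\sigma^si,\omega^sa)$ for some $s$. Summing over $s$ and $a$ gives (R2) by the residue theorem.
\end{proof}

Let $W=W'\oplus W''$ be a $G$-stable decomposition, and let $\N',\A'$ refer to $W'$. Put $\bM^\sharp=\bM(W',W')\oplus\bM(W'',W)\subset\bM$. Let $\B$ be the complex $\A'\boxtimes\kk$ on $\bM^\sharp$, extended by zero to $\bM$. The closed embedding $\jmath:\N'\times\bM(W'',W)\to\N$ induces morphisms $\jmath_*:\B\to\A$ and $\jmath^*:\A\to\B$. Its codimension in $\N_v$ is $g_{W''}(v)+\dim\bM(W',W'')$.

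\begin{Lem}\label{Lem:j}
The morphism $\rho=\jmath^*$ commutes with all $x^-_{i,r}$. There is an invertible diagonal class $c$, equal to $1$ for $v=0$, such that $\iota=\jmath_*\circ c$ commutes with all $x^+_{i,r}$.
\end{Lem}
\begin{proof}
The square formed by $\jmath$ and the projections $p'$ for $W'$ and $W$ is cartesian. It is transversal, since by \eqref{Eq:dim} the relative dimension of $p'$ does not depend on $W$. So $\jmath^*$ commutes with $p'_*p^*$, and $\jmath_*$ commutes with $p_*p'^*$, also after inserting tautological classes. The only factor in $x^\pm_{i,r}$ which depends on $W$ is $\theta_k=\theta'_k\theta''_k$. We may therefore take $c=\prod_k\prod_{y\in V_k}\theta_k''(y)^{-1}$.
\end{proof}

\section{Tensor products and real simple modules}\label{Sec:tensor}

\subsection{Transversal slices and tensor products}\label{Ssec:slice}

Let $\xi_1,\dots,\xi_d$ be rigid maps for graded spaces $W^1,\dots,W^d$, and lift $\xi_\nu$ to $\bM(W^\nu,W^\nu)$. Choose subspaces $E_{\nu\nu'}\subset\bM(W^\nu,W^{\nu'})$ which map isomorphically onto $E(\xi_\nu,\xi_{\nu'})$. In particular $E_{\nu\nu}=0$. Put
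$$W=\bigoplus W^\nu,\qquad\xi=\bigoplus\xi_\nu,\qquad E=\bigoplus_{\nu,\nu'}E_{\nu\nu'},\qquad E^+=\bigoplus_{\nu>\nu'}E_{\nu\nu'} .$$
Let $T=(\C^\times)^d$ act on $W^\nu$ with weight $x_\nu$, so that $H_T^*(\mathrm{pt})^\wedge=\cO$. Let $i:E^+\to E$ be the inclusion, and define $s:E\to\bM$ by $s(\eta)=\xi+\eta$. We put
$$M(\xi_1,\dots,\xi_d)=H_T^*(E^+,i^!s^*\A)^\wedge .$$
Its component for $v=0$ is $\cO\cdot[E^+]$. We call $[E^+]$ the top vector.

\begin{Lem}\label{Lem:slice}
(1) The natural morphism $s^*\A\to s^!\A[2\dim\bM-2\dim E]$ is an isomorphism in a neighborhood of $E^+$.

(2) $M(\xi_1,\dots,\xi_d)$ is a $\tU\otimes\cO$-module. It is free over $\cO$ of rank $\prod_\nu\dim H^*(\Gr(K_{\xi_\nu}),\varphi)$, where $\Gr=\bigsqcup_v\Gr_v$.
\end{Lem}
\begin{proof}
Let $\pi:\M\to E$ be the base change along $s$ of the critical locus of $\N$, so that $s^*\A=\pi_*\varphi$. Let $Y\subset\N\times_\bM E$ be the open set of points $(B,b,\eta)$ at which the linear map
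$$\Hom(V,W^+)\oplus E\to\Hom(V,W^-),\qquad(b',\eta')\mapsto(\xi+\eta)(B,b')+\eta'(B,b)$$
is surjective. Then $Y$ is smooth over the stacks $[R_v/G_v]$, and has codimension $\dim\bM-\dim E$ in $\N$. It contains $\pi^{-1}(0)$, because $E\to E(K_\xi,\xi)\to E(V,\xi)$ is surjective for $V\subset K_\xi$. Since $\pi$ is proper, $Y$ contains the preimage of a $T$-stable neighborhood of $0$.

Let $\lambda$ be a cocharacter of $T$ with strictly decreasing weights. Its attracting set in $E$ is $E^+$, which it contracts to $0$. So the above neighborhood contains $E^+$. Both $Y$ and $\N$ are smooth over the stacks from which $\varphi$ is pulled back. Now (1) follows from relative purity and proper base change.

For (2), the module is the completion of the equivariant cohomology of $\varphi$ with supports in $\pi^{-1}(E^+)$, which is the attracting set of $\lambda$ in $\M$. Its components with $|v|>\dim K_\xi$ are empty, so Proposition \ref{Prop:rel} gives the action of $\tU$. The fixed locus in $\M$ is $\prod\Gr(K_{\xi_\nu})$. Near it, $Y^T$ is the product of the varieties $Y$ for the single maps $\xi_\nu$, and $w$ is the sum of their functions.

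An equivariant projective embedding of $\M$ over $E$ gives a filtration of $\pi^{-1}(E^+)$ by closed subsets, whose successive differences are the attracting sets of open and closed parts of the fixed locus. The cohomology with supports in such a difference is the cohomology of a hyperbolic localization of $\varphi$. On each connected component this localization is a shift of $\varphi\boxtimes\dots\boxtimes\varphi$. In particular it is a shifted perverse sheaf on a space with trivial $T$-action, so its equivariant cohomology is free. The connecting maps of the filtration vanish over the fraction field by the localization theorem. By induction their targets are free, so they vanish.
\end{proof}

Let us call a rigid map $\xi$ \emph{admissible} if $\dim H^*(\Gr(K_\xi),\varphi)=\dim L(m_W)$. We shall see in Proposition \ref{Prop:adm} that this is automatic.

\begin{Thm}\label{Thm:tensor}
Let $\xi_1,\dots,\xi_d$ be admissible, and put $L_\nu=L(m_{W^\nu})$. There is a unique isomorphism of $\tU\otimes\cO$-modules
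$$M(\xi_1,\dots,\xi_d)\cong\hV(L_1,\dots,L_d)$$
which preserves the top vectors.
\end{Thm}
\begin{proof}
Call the two modules $M$ and $\hV$. Their top vectors have the same $\ell$-weight. By (U3), $\hV_\bK$ is the simple quotient of the submodule of $M_\bK$ generated by the top vector. The dimensions agree by Lemma \ref{Lem:slice}, so we may identify $M_\bK=\hV_\bK$. We show that the lattices coincide by induction on $d$, the case $d=0$ being trivial.

\emph{The inclusion $\hV\subset M$.} Take $W'=W^1\oplus\dots\oplus W^{d-1}$ in Lemma \ref{Lem:j}. Then $s(E^+)\subset\bM^\sharp$. Apply $H_T^*(E^+,i^!s^!-)^\wedge$ to $\iota$. By Lemma \ref{Lem:slice}(1) and induction, we get an $\cO$-linear map
$$\iota:\hV'\to M,\qquad\hV'=\hV(L_1,\dots,L_{d-1})[\![x_d]\!],$$
which commutes with the $x^+_{i,r}$ and preserves the top vectors.

Let $\su_d\in L_d$ be the top vector, and consider the map $\hV'\to\hV$, $u\mapsto u\otimes\su_d$. It commutes with each $x^+_{i,0}$ up to a non-zero factor. By (U2), it commutes with each $h_{i,r}$ up to adding a scalar. After rescaling on the weight spaces, it therefore commutes with all $x^+_{i,r}$ and preserves the top vectors. It then equals $\iota$. Indeed, by descending induction on the weight, the values of the difference are killed by all $x^+_{i,r}$ and lie below the top weight, so they vanish by (U3). Hence $\hV'\otimes\su_d\subset M$.

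For modules $P,P'$ over a Hopf algebra with bijective antipode and $u\in P'$, the submodule generated by $P\otimes u$ is $P\otimes Uu$. By Nakayama's lemma, $\su_d$ generates $L_d\otimes\cO$ over $U\otimes\cO$. So $\hV\subset M$.

\emph{The inclusion $M\subset\hV$.} Take $W'=W^2\oplus\dots\oplus W^d$. The subspace $s^{-1}(\bM^\sharp)\subset E$ meets $E^+$ transversally, in the space $E^+$ for $(\xi_2,\dots,\xi_d)$. Applying $H_T^*(E^+,i^!s^*-)^\wedge$ to $\rho$, we get by induction a map
$$\rho:M\to\hV'',\qquad\hV''=L_2\otimes\dots\otimes L_d\otimes\cO,$$
which commutes with the $x^-_{i,r}$ and preserves the top vectors. Let $\su_1^*\in L_1^*$ be the coefficient of the top vector. As before, $\su_1^*\otimes1$ has the same properties after rescaling on the weight spaces. The two maps agree on $\hV_\bK$, since the top vector generates it under the $x^-_{i,r}$.

The linear forms $f\in L_1^*\otimes\cO$ with $(f\otimes1)(M)\subset\hV''$ form a right $U\otimes\cO$-submodule, by the identity $u\otimes1=\sum(1\otimes S^{-1}u_{(2)})\Delta u_{(1)}$ with the antipode $S$. This submodule contains $\su_1^*$, so it is everything by Nakayama's lemma. Hence $M\subset\hV$.
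\end{proof}

\subsection{Poles of $R$-matrices}

\begin{Prop}\label{Prop:pole}
If $\xi_1,\xi_2$ are admissible, then $\oo(L_1,L_2)=\dim E(\xi_1,\xi_2)$.
\end{Prop}
\begin{proof}
Put $n=\dim E_{12}$ and $K_\nu=K_{\xi_\nu}$. We have $M(\xi_1,\xi_2)=\Ext_T^*(\kk_{E_{21}},s^*\A)^\wedge$. After exchanging $x_1$ and $x_2$, we also have $M(\xi_2,\xi_1)=\Ext_T^*(\kk_{E_{12}},s^*\A)^\wedge$. The restriction and Gysin morphisms $\kk_{E_{12}}\to\kk_{\{0\}}\to\kk_{E_{21}}[2\dim E_{21}]$ induce a $\tU$-linear map $\Theta:M(\xi_1,\xi_2)\to M(\xi_2,\xi_1)$. It sends $[E_{21}]$ to $[\{0\}]=\pm(x_1-x_2)^n[E_{12}]$. So $\Theta=\pm(x_1-x_2)^nR_1$, and it remains to see that $\Theta$ is not divisible by $x_1-x_2$.

Take $W'=W^1$ in Lemma \ref{Lem:j}, and consider the endomorphism $\rho\,\Theta\,\jmath_*$ of $H^*(\Gr_v(K_1),\varphi)\otimes\cO$. It is injective. Indeed, by the previous proof $\jmath_*$ is injective with image $L_1\otimes\su_2\otimes\cO$, and the kernel of $\rho$ is that of $\su_2^*\otimes1$. By (U2), these two spaces are stable under the $\psi^\pm_{i,r}$ and have no common $\ell$-weight over $\bK$. Moreover $\rho\,\Theta\,\jmath_*$ is homogeneous of degree $2(n+g_{W^2}(v))$, by the case $v=0$ and the formula for the codimension of $\jmath$. If this degree is zero, the endomorphism is bijective. It therefore suffices to find $v$ with $g_{W^2}(v)=-n$ and $H^*(\Gr_v(K_1),\varphi)\neq0$.

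Let $K'\subset K_1$ be the common kernel of all homomorphisms $K_1\to K_2$, and let $v$ be its dimension vector. Then $K_1/K'$ embeds into a sum of copies of $K_2$, so $E(K_1/K',\xi_2)=0$ by rigidity. The six-term exact sequence coming from \eqref{Eq:E} gives $\Hom_\Lambda(K',K_2)=0$ and $\dim E(K',\xi_2)=n$. Hence $g_{W^2}(v)=-n$. Any $K''\in\Gr_v(K_1)$ has $\dim E(K'',\xi_2)\le n$. By \eqref{Eq:E} this forces $\Hom_\Lambda(K'',K_2)=0$, so $K''=K'$. Thus $\Gr_v(K_1)$ is an isolated critical point of $w$ on the smooth variety $Y$ for $\xi_1$, and its Milnor number is positive.
\end{proof}

\subsection{Simple modules}

\begin{Lem}\label{Lem:fundadm}
The map in Lemma \ref{Lem:fund}(1) is admissible.
\end{Lem}
\begin{proof}
We argue by uniqueness of the dominant monomial (cf.~\cite{VV23b} for this realization). The stalk $H^*(\Gr(K_\xi),\varphi)$ is a finite-dimensional $\tU$-module, whose $v$-component has $\ell$-weight $Y_{[i,a]}A^{-v}$. By (U1), its composition factors are modules $L(m)$ with $m$ dominant. Let $v\ne0$ be the dimension vector of a submodule of $K_\xi$. Its support contains the vertex $[i,aq_i]$ of the socle. Choose $[j,aq^s]$ in the support with $s+\sd_j$ maximal. Then $s+\sd_j>0$, and $Y_{[j,aq^{s+\sd_j}]}$ has a negative exponent in $Y_{[i,a]}A^{-v}$. So the only dominant $\ell$-weight is $Y_{[i,a]}$, and it occurs once.
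\end{proof}

\begin{Prop}\label{Prop:Euler}
For every $W$ and $v$, the dimension of $L(m_W)_v$ is the rank of multiplication by the Euler class of $\Hom(V,W^-)$ on $H(X_v,w)$.
\end{Prop}
\begin{proof}
Recall that $\N_v$ is a subbundle of $X_v\times\bM$ with quotient $\Hom(V,W^-)$. Pull-back and integration along the fibers identify $H^*(\bM,\A_v)$ and $H_c^*(\bM,\A_v)$ with $H(X_v,w)$. Multiplication by the Euler class then becomes the cup product with the class of a point of $\bM$. For any point $i_\xi:\{\xi\}\to\bM$, this factors as
\begin{equation}\label{Eq:factor}
H^*(\bM,\A)\to H^*(i_\xi^*\A)\to H^*(i_\xi^!\A)\to H_c^*(\bM,\A).
\end{equation}
The three maps commute with the Hecke operators and are bijective for $v=0$.

Split $W$ into graded lines, ordered as in (U5), and let $\xi$ be the direct sum of the maps $\xi_\nu$ of Lemma \ref{Lem:fund}(1). By Lemma \ref{Lem:fundadm} and Proposition \ref{Prop:pole}, we have $E^+=E$ for this order and $E^+=0$ for the reverse order. Since $\lambda$ contracts $E$, the module $M(\xi_1,\dots,\xi_d)$ is $H_T^*(i_\xi^*\A)^\wedge$. By Lemma \ref{Lem:slice}(1), $M(\xi_d,\dots,\xi_1)$ is $H_T^*(i_\xi^!\A)^\wedge$. Both are free over $\cO$, so ordinary cohomology is obtained by setting all $x_\nu=0$. By Theorem \ref{Thm:tensor}, the middle map of \eqref{Eq:factor} is a homomorphism $L_1\otimes\dots\otimes L_d\to L_d\otimes\dots\otimes L_1$ which is non-zero on the top vector. By (U5), its image is $L(m_W)$, the first map is surjective, and the last map is injective.
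\end{proof}

\begin{Prop}\label{Prop:adm}
Every rigid map is admissible.
\end{Prop}
\begin{proof}
Use \eqref{Eq:factor} for the rigid map $\xi$. The middle map is bijective by Lemma \ref{Lem:slice}(1) with $d=1$, and the last map is dual to the first. By Proposition \ref{Prop:Euler}, it suffices to show that the first map is surjective.

Let $O\subset X_v$ be the open set where $b'\mapsto\xi(B,b')$ maps $\Hom(V,W^+)$ onto $\Hom(V,W^-)$. Let $\widehat O=\{(B,b,b')\}$ be the kernel bundle over $O$. The locus $Y\subset O$ where $\xi(B,b)=0$ is the $v$-component of the variety $Y$ in Lemma \ref{Lem:slice}. Its critical locus is $\Gr_v(K_\xi)$, and the map in question is the pull-back $H(X_v,w)\to H(Y,w)$.

We apply Lemma \ref{Lem:ext} repeatedly. Any $\alpha\in H(Y,w)$ is extendable. Pull it back along $(B,b,b')\mapsto(B,b')$ to the open subset of $\widehat O$ where $(B,b')$ is stable, and extend the result to an extendable class $\widehat\alpha$ on $\widehat O$. The restriction $\alpha_0$ of $\widehat\alpha$ to the zero section is extendable, so it comes from $X_v$. Since $\widehat O\to O$ is a vector bundle, $\widehat\alpha$ is the pull-back of $\alpha_0$. Pulling back along the map $Y\to\widehat O$, $(B,b)\mapsto(B,b,b)$, we find $\alpha=\alpha_0|_Y$.
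\end{proof}

\subsection{Real simple modules}

\begin{Prop}\label{Prop:real}
If $L(m_W)$ is real, then $\Hom_\Lambda(\I^+,\I^-)$ contains a rigid map.
\end{Prop}
\begin{proof}
Put $L=L(m_W)$, and let $X_v^{(n)}$ be the variety $X_v$ for $W^{\oplus n}$. By (U4) and Proposition \ref{Prop:Euler}, $\dim(L^{\otimes n})_v$ is the rank of the Euler class of $\Hom(V,W^-)^{\oplus n}$ on $H(X_v^{(n)},w)$.

\emph{Step 1. If $v\neq0$ and $L_v\neq0$, then $g(v)>0$.}

The space $H(X^{(n)}_v,w)$ lies in degrees between $0$ and $2\dim R_v+2ng^+(v)$, and the Euler class has degree $2ng^-(v)$. If $g(v)\le0$, it therefore kills all classes of degree larger than $2\dim R_v$. Consider the open substack of $\Lambda$-modules $V$ whose socle is supported in the support of $W^+$. The critical locus of $X_v^{(n)}$ is the set of injective maps in the vector bundle $\Hom_\Lambda(V,(\I^+)^{\oplus n})$ over this stack. Its complement has codimension larger than $n-|v|$ in each fiber. So, in any fixed degree, $H(X^{(n)}_v,w)$ is independent of $n$ for large $n$. Thus $\dim(L^{\otimes n})_v$ would be bounded. But it is at least $n$.

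Define the slope of a non-zero dimension vector, or representation, by $\mu(v)=g(v)/|v|$. Since $L$ is finite-dimensional, Step 1 gives $\epsilon>0$ such that
\begin{equation}\label{Eq:slope}
\mu(v)\ge\epsilon\quad\text{whenever $v\neq0$ and $(L^{\otimes n})_v\ne0$ for some $n$.}
\end{equation}

\emph{Step 2. If $V\ne0$ is a finite-dimensional $\Lambda$-module all of whose non-zero submodules have positive slope, then $\mu(V)\ge\epsilon$.}

Let $v$ be the dimension vector of a counterexample of smallest dimension, so that $0<\mu(v)<\epsilon$. Call a representation of dimension $v$ \emph{$\mu$-semistable} (resp.~\emph{$\mu$-stable}) if its proper non-zero subrepresentations have slope at least (resp.~larger than) $\mu(v)$. By minimality, the counterexample is $\mu$-stable, and so is every $\mu$-semistable $\Lambda$-module of dimension $v$.

Choose a rational number $c$ with $0<c<\mu(v)$ such that no $u$ with $0<u\le v$ has slope in $[c,\mu(v))$. Take a large $n$ with $nc\in\Z$. Let $W'$ be obtained from $(W^-)^{\oplus n}$ by adding $\C^{nc}$ at each vertex of the support of $v$, and put $\mathcal E=\Hom(V,W')$. Put $X=X_v^{(n)}$. By \eqref{Eq:slope}, $\eu(\mathcal E)$ acts by zero on $H(X,w)$.

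Let $X'$ be the moduli space of pairs $(B,b)$, with $b\in\Hom(V,(W^+)^{\oplus n})$, such that $B$ is $\mu$-semistable and $\Ker b$ contains no non-zero subrepresentation of slope $\mu(v)$. It is smooth, connected and projective over $R_v/\!/G_v$ \cite{ER}. Its critical locus consists of the $\mu$-stable $\Lambda$-modules with $b\ne0$. This is projective, and non-empty since $g^+(v)>0$.

Orient the Dynkin diagram, and let $\C^\times$ scale the arrows $\alpha_{ji}$ which follow the orientation, on each component of $\widehat Q$. Then $w$ has weight one. Every oriented cycle has positive weight, because the Dynkin diagram is a tree, so $R_v/\!/G_v$ is contracted. By Lemma \ref{Lem:nonzero}, $H(X',w)\ne0$.

Over the moduli space $X^{\rm st}$ of $\mu$-stable representations, $X'$ is a bundle of projective spaces of dimension $ng^+(v)-1$. On its fibers, $V^*$ and $\mathcal E$ are sums of copies of $\cO(1)$, and the rank of $\mathcal E$ is less than $ng^+(v)$ since $c<\mu(v)$. By the Leray-Hirsch theorem, $H(X^{\rm st},w)\ne0$, and multiplication by $\eu(\mathcal E)$ is injective on its pull-back. So $\eu(\mathcal E)$ does not act by zero on $H(X',w)$.

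We get a contradiction by showing that $\eu(\mathcal E)$ has the same rank on $X$ and $X'$. Let $\eta:(\I^+)^{\oplus n}\to\I(W')$ be a generic homomorphism. The submodules of $(\I^+)^{\oplus n}$ of dimension $u\le v$ depend on at most $\dim R_u+ng^+(u)$ parameters. Vanishing on one of them imposes $n(g^-(u)+c|u|)$ independent linear conditions on $\eta$. So, for large $n$, $\Ker\eta$ has no non-zero submodule of dimension $u\le v$ with $\mu(u)<c$, and hence none with $\mu(u)<\mu(v)$.

On the critical loci of $X$ and $X'$, regard $b$ as a homomorphism $V\to(\I^+)^{\oplus n}$, and consider the section $\eta\circ b$ of $\mathcal E$. At a zero in $X$, the module $V$ embeds into $\Ker\eta$, so it is $\mu$-semistable. At a zero in $X'$, the map $b$ is injective, since proper non-zero quotients of $V$ have slope less than $\mu(v)$. So the two zero loci are the same compact subset of the common open set $O=X\cap X'$. Consequently $\eu(\mathcal E)$ acts on $H(X,w)$ as a composition
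$$H(X,w)\to H(O,w)\to H_c(O,w)\to H_c(X,w)=H(X,w).$$
The middle map is the product with the localized Euler class, and the last map is dual to the first. The same holds for $X'$, with the same middle map. By Lemma \ref{Lem:ext}, the image of the first map is the space of extendable classes in both cases. So the ranks agree, and Step 2 is proved.

\emph{Step 3. Conclusion.}

For a finite set $\Sigma\subset\hI$, let $\Lambda_\Sigma$ be the finite-dimensional quotient of $\Lambda$ by the idempotents outside $\Sigma$. Take $\Sigma$ so large that the spaces of paths between the vertices of the support of $W^+\oplus W^-$ are unchanged. It is then enough to find a rigid map over $\Lambda_\Sigma$.

A non-zero $\Lambda_\Sigma$-module $V$ defines a \emph{wall} in $\mathbb R^\Sigma$. It consists of the linear forms which vanish on $V$ and are non-negative on its submodules. We use Asai's theorem \cite[Theorem 1.4]{Asa21} in its dual form: each connected component of the complement of the closure of all walls is the open cone spanned by the classes of the indecomposable summands of a two-term silting complex of injectives. These classes form a basis of $\Z^\Sigma$, and any direct sum of copies of the summands is a rigid map.

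By Step 2, the open box $\{g-\delta\mid0<\delta_k<\epsilon\text{ for all }k\in\Sigma\}$ meets no wall. So $g$ lies in the closure of one of these cones, and is the class of a rigid map. After removing contractible summands, the source and target of this map have no common summand \cite[Proposition 2.5]{AIR}. They then differ from $\I^+$ and $\I^-$ by the same injective module, and we add its identity map.
\end{proof}

\section{Generalized quantum affine Schur-Weyl duality}\label{Sec:SW}

\subsection{Quiver Hecke algebra and Kang-Kashiwara-Kim's bimodule}

Let $\{L_j\}_{j\in J}$ be a family of real simple modules. Let $\Gamma$ be the quiver on $J$ with $\oo_{jj'}=\oo(L_j,L_{j'})$ arrows from $j$ to $j'$ for $j\ne j'$, and with no loops. Fix a $J$-graded space $D$ with dimension vector $\beta$ and total dimension $d$. Let $E_\beta$ be the space of representations of $\Gamma$ on $D$, and let $G_\beta=\prod GL(D_j)$. Let $J^\beta$ be the set of sequences $\ii=(i_1,\dots,i_d)$ of content $\beta$.

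The quiver Hecke algebra $H_\Gamma(\beta)$ can be defined through its faithful right action on $P_\beta=\bigoplus_{\ii\in J^\beta}\kk[x_1,\dots,x_d]1_\ii$ \cite{KL09,Rou12}. It is generated by the projections $e(\ii)$, the multiplications by $x_\nu$, and the operators
$$
(f1_\ii)\tau_\nu=\begin{cases}(x_\nu-x_{\nu+1})^{-1}(f^{s_\nu}-f)1_\ii&\text{if }i_\nu=i_{\nu+1},\\
(x_{\nu+1}-x_\nu)^{\oo_{i_\nu i_{\nu+1}}}f^{s_\nu}1_{\ii s_\nu}&\text{otherwise.}\end{cases}
$$
Put $\hH_\Gamma(\beta)=H_\Gamma(\beta)^\wedge$. Kang-Kashiwara-Kim's bimodule is
$$\hV^{\otimes\beta}=\bigoplus_{\ii\in J^\beta}\hV(L_{i_1},\dots,L_{i_d}).$$
On it, $e(\ii)$ acts by projection, $x_\nu$ by multiplication, and, for $u$ in the summand $\ii$,
\begin{equation}\label{Eq:tau}
u\,\tau_\nu=\begin{cases}(x_\nu-x_{\nu+1})^{-1}(R_\nu u-u)&\text{if }i_\nu=i_{\nu+1},\\
(x_{\nu+1}-x_\nu)^{\oo_{i_\nu i_{\nu+1}}}R_\nu u&\text{otherwise.}\end{cases}
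\end{equation}
In \cite{KKK18} the local coordinate is $e^{x_\nu}-1$ instead of $x_\nu$. Since the ratio $(e^{x_\nu}-e^{x_{\nu+1}})/(x_\nu-x_{\nu+1})$ is a unit, this changes the action only by an automorphism of $\hH_\Gamma(\beta)$. The same change of coordinates occurs in \cite{Fuj20}.

Let $\F_\ii$ be the variety of pairs $(\eta,F_\bullet)$, where $\eta\in E_\beta$ and $0=F_0\subset\dots\subset F_d=D$ is an $\eta$-stable graded flag with $F_\nu/F_{\nu-1}$ a line in degree $i_\nu$. Put $\F_\beta=\bigsqcup\F_\ii$ and $\cZ_\beta=\F_\beta\times_{E_\beta}\F_\beta$. Let $\cL_\beta$ be the push-forward of the constant sheaf along $\F_\beta\to E_\beta$.

\begin{Thm}[Varagnolo-Vasserot \cite{VV11}, Rouquier \cite{Rou12}]\label{Thm:VV}
Identify $\Ext^*_{G_\beta}(\cL_\beta,\kk)=H_*^{G_\beta}(\F_\beta)$ with $P_\beta$ by $[\F_\ii]=1_\ii$ and $c_1(F_\nu/F_{\nu-1})=x_\nu$. Then the right action of $\Ext^*_{G_\beta}(\cL_\beta,\cL_\beta)=H_*^{G_\beta}(\cZ_\beta)$ on it is faithful, with image $H_\Gamma(\beta)$.
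\end{Thm}

\subsection{Geometric construction of the bimodule}

Write $L_j=L(m_{W^j})$. By Propositions \ref{Prop:real} and \ref{Prop:adm}, there is an admissible rigid map $\xi_j$ for $W^j$. Choose lifts and subspaces $E_{jj'}$ as in Subsection \ref{Ssec:slice}. By Proposition \ref{Prop:pole}, $\dim E_{jj'}$ is the number of arrows from $j$ to $j'$ in $\Gamma$. Hence we may put
$$
W=\bigoplus_jD_j\otimes W^j,\qquad\xi=\bigoplus_j1\otimes\xi_j,\qquad E_\beta=\bigoplus_{j,j'}\Hom(D_j,D_{j'})\otimes E_{jj'}\subset\bM .
$$
The group $G_\beta$ acts on $W$ and fixes $\xi$. We define
$$\M_\beta=\{(\eta,V)\mid\eta\in E_\beta,\ V\subset K_{\xi+\eta}\text{ a submodule},\ \dim V\le N\},$$
with its projective morphism $\pi:\M_\beta\to E_\beta$. Over the image of $\F_\beta$ the bound on $\dim V$ is automatic, as we saw in the proof of Lemma \ref{Lem:slice}. We have $\pi_*\varphi=s^*\A$ for $s(\eta)=\xi+\eta$. By adjunction and base change,
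\begin{equation}\label{Eq:bimod}
H^*_{G_\beta}(\M_\beta\times_{E_\beta}\F_\beta,\mathrm{pr}_1^!\varphi)^\wedge=\Ext_{G_\beta}^*(\cL_\beta,s^*\A)^\wedge .
\end{equation}
The classes $x^\pm_{i,r}$ and $\psi^\pm_{i,r}$ act on this space from the left, through $\A$. The algebra $H_*^{G_\beta}(\cZ_\beta)^\wedge=\hH_\Gamma(\beta)$ acts from the right, through $\cL_\beta$. The two actions commute.

\begin{Thm}\label{Thm:main}
The left operators make \eqref{Eq:bimod} a $U$-module, and the resulting $(U,\hH_\Gamma(\beta))$-bimodule is isomorphic to $\hV^{\otimes\beta}$. The isomorphism sends the classes $[\F_\ii]$ to the top vectors.
\end{Thm}
\begin{proof}
\emph{The left action.} Fix $\ii\in J^\beta$ and a graded basis of $D$ of type $\ii$. This gives a maximal torus and a Borel subgroup $T\subset B_\ii\subset G_\beta$. It also identifies $(W,\xi,E_\beta)$ with the data of Subsection \ref{Ssec:slice} for $(\xi_{i_1},\dots,\xi_{i_d})$. We have $\F_\ii=G_\beta\times^{B_\ii}E^+$. So the $\ii$-summand of \eqref{Eq:bimod} is $H_T^*(E^+,i^!s^*\A)^\wedge$, naturally in $\A$. Here $[\F_\ii]$ corresponds to $[E^+]$, and $c_1(F_\nu/F_{\nu-1})$ to $x_\nu\in\cO$. By Theorem \ref{Thm:tensor}, this summand is $\hV(L_{i_1},\dots,L_{i_d})$ as a $\tU\otimes\cO$-module. In particular, the action of $\tU$ factors through $U$, and the actions of $e(\ii)$ and $x_\nu$ are the required ones.

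\emph{The right action.} Here we follow \cite{Fuj20}. Consider, on the $\ii$-summand, the operator $u\mapsto(x_\nu-x_{\nu+1})(u\tau_\nu)+u$ if $i_\nu=i_{\nu+1}$, and $u\mapsto u\tau_\nu$ otherwise. It is $U$-linear. It is $s_\nu$-semilinear, because the corresponding identities with the $x_{\nu'}$ hold on the faithful module $P_\beta$. By (U3), it is determined by its value on the top vector. The component $v=0$ of \eqref{Eq:bimod} is $P_\beta^\wedge$ by Theorem \ref{Thm:VV}. So this value is $[\F_\ii]$ in the first case and $(x_{\nu+1}-x_\nu)^{\oo_{i_\nu i_{\nu+1}}}[\F_{\ii s_\nu}]$ in the second. This proves \eqref{Eq:tau}.
\end{proof}

\subsection{The Dynkin case}

Suppose that $\Gamma$ is a Dynkin quiver of type $\mathsf{ADE}$. The simple $G_\beta$-equivariant perverse sheaves on $E_\beta$ are the complexes $\mathcal{IC}_{\mathbb O}$ of the orbits $\mathbb O$, and all of them occur in $\cL_\beta$ \cite{Lus90}. Their multiplicity spaces $S_{\mathbb O}$ in $\cL_\beta$ are the simple $\hH_\Gamma(\beta)$-modules. Let $\mathsf F=\hV^{\otimes\beta}\otimes_{\hH_\Gamma(\beta)}-$ be the duality functor.

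\begin{Cor}\label{Cor:Dynkin}
For suitable gradings on the spaces $\mathsf F(S_{\mathbb O})$, we have
$$
\pi_*\varphi\cong\bigoplus_{\mathbb O}\mathsf F(S_{\mathbb O})\otimes\mathcal{IC}_{\mathbb O},\qquad
\Ext^*_{G_\beta}(\pi_*\varphi,\pi_*\varphi)^\wedge\cong\End_{\hH_\Gamma(\beta)}(\hV^{\otimes\beta}).
$$
In particular, the Hecke operators define a homomorphism from $U$ to this Yoneda algebra. If $\mathsf F$ kills no simple module, then $\hV^{\otimes\beta}$ gives a Morita equivalence between this algebra and $\hH_\Gamma(\beta)$.
\end{Cor}
\begin{proof}
In type $\mathsf{ADE}$ the functor $\mathsf F$ is exact \cite{KKK18} (see also \cite{KKOP}). By Theorem \ref{Thm:main}, the finitely generated graded $H_\Gamma(\beta)$-module $\Ext^*_{G_\beta}(\cL_\beta,\pi_*\varphi)$ is therefore projective. So there are a finite direct sum $\mathcal P$ of shifts of the $\mathcal{IC}_{\mathbb O}$ and a morphism $\mathcal P\to\pi_*\varphi$ which becomes an isomorphism under $\Ext^*_{G_\beta}(\cL_\beta,-)$. Its cone is right orthogonal to all shifts of the $\mathcal{IC}_{\mathbb O}$. These generate the equivariant derived category, so the cone is zero. Tensoring the projective module with $S_{\mathbb O}$ gives the multiplicity space of $\mathcal{IC}_{\mathbb O}$. The other assertions follow because $\Ext^*_{G_\beta}(\cL_\beta,-)$ is fully faithful on sums of shifted summands of $\cL_\beta$, and sends a sum containing every $\mathcal{IC}_{\mathbb O}$ to a projective generator.
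\end{proof}

\begin{Rem}
The last hypothesis holds for every strong duality datum, in any affine type \cite{KKOP}. For the family attached to a Dynkin quiver $Q$ in \cite{Fuj20}, the quiver $\Gamma$ is opposite to $Q$. So our $E_\beta$ is dual to the space used there, and $\M_\beta$ is not the graded Nakajima variety itself. Nevertheless, the Yoneda algebra above is isomorphic to the completed convolution algebra of that variety, since both are the centralizer of the quiver Hecke algebra in $\hV^{\otimes\beta}$. For general $\Gamma$ we do not claim that $\pi_*\varphi$ is semisimple. In that generality, the relations of $U$ other than (R0)--(R2) are proved on the bimodule, and not in the Yoneda algebra.
\end{Rem}

\end{document}
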